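\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=25mm, a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}

\title{On the unboundedness of Fourier--Mukai partners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Y. Kawamata conjectured that a smooth projective variety has finitely many Fourier--Mukai partners.
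J. Lesieutre found a counterexample, but his partners are all members of one family.
We show that the conjecture fails even up to deformation: over every field, finite fields included, there is a threefold whose Fourier--Mukai partners do not form a bounded family.

Over the complex numbers the partners have infinitely many homotopy types, and such threefolds exist in each of the Kodaira dimensions $-\infty,0,1,2$.
We finish by embedding the derived categories of all Hirzebruch surfaces in the derived category of a single variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite[Conjecture 1.5]{Kaw02}, Kawamata conjectured that a smooth projective variety $X$ has only finitely many Fourier--Mukai partners, {\it i.e.}, smooth projective varieties $Y$ with $\Db(Y)\simeq\Db(X)$.
Over $\CC$ this holds when $K_X$ or $-K_X$ is ample \cite{BO01}, for surfaces \cite{BM01}, \cite{Kaw02}, and for abelian varieties \cite{Orl02}.
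Moreover, the set of partners is always countable \cite{AT09}.

A counterexample was given by Lesieutre \cite{Les15}.
Consider the blow-up of $\PP^3$ at eight very general points.
The Cremona transformation centred at four of the points lifts to a composition of flops, whose target is the blow-up of $\PP^3$ at eight other points.
Flops do not change the derived category, and by iterating one obtains infinitely many non-isomorphic partners.

These partners are all fibres of the same smooth projective family.
Furthermore, over a finite field there are only finitely many configurations of eight points to choose from.
Hence, the example leaves room for a weaker form of the conjecture, namely that the Fourier--Mukai partners of a variety form a \emph{bounded} family.
Over $\CC$ this would imply that the derived category determines the underlying manifold up to finitely many choices.
To our knowledge neither this form of the conjecture nor the original one over finite fields has been decided.

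Our main result disproves both.

\begin{thm}[Theorem \ref{thm:rational}]
Let $k$ be any field.
There exist geometrically rational smooth projective threefolds $X_1,X_2,\dots$ over $k$ which have equivalent derived categories, are pairwise non-isomorphic over $\bar k$, and of which no infinite subset is bounded.
If $k=\CC$, no two of them are homotopy equivalent.
\end{thm}

The phenomenon is not special to rational varieties.

\begin{thm}[Theorem \ref{thm:kodaira} and Corollary \ref{cor:higher}]
Let $n\geq 3$ and $\kappa\in\{-\infty,0,1,\dots,n-1\}$.
There exists a smooth complex projective variety of dimension $n$ and Kodaira dimension $\kappa$ whose Fourier--Mukai partners are not bounded.
If $n=3$, the partners have infinitely many homotopy types.
\end{thm}

Let us describe the construction in the case $\kappa=0$.
Schoen's Calabi--Yau threefold \cite{Sch88} is the fibre product of two rational elliptic surfaces, and every pair of sections gives a curve on it that can be flopped.
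This does not yet produce infinitely many partners: the curves are permuted by translations, and Namikawa proved that the threefold has finitely many minimal models up to isomorphism \cite{Nam91}.
We destroy the symmetry by blowing up one curve that avoids infinitely many of the flopping curves.
The flops survive and remain projective, and we tell them apart by a lattice that can be read off from the cubic intersection form.

\begin{rmk}
The idea of changing the topology of a threefold by flopping curves of growing degree is classical for Moishezon manifolds, see Friedman \cite{Fri91}.
The manifolds obtained in this way from a quintic threefold are not projective.
\end{rmk}

\begin{rmk}
Our partners are birational to each other, and they are neither minimal nor of general type.
Thus, we do not decide Kawamata's conjecture for minimal varieties, for varieties of general type, or up to birational equivalence.
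\end{rmk}

Finally, we replace equivalences by fully faithful functors.
By gluing dg-categories, we show that in this setting boundedness fails already for surfaces.

\begin{thm}[Theorem \ref{thm:gluing}]
Let $Y$ be a smooth projective variety and $L$ a line bundle on $Y$.
There exists a smooth projective scheme $V$ such that $\Db(\PP(\OO_Y\oplus L^{m}))$ is equivalent to an admissible subcategory of $\Db(V)$ for every $m\in\ZZ$.
\end{thm}

\section{Generalities}

In this section we collect standard facts on bounded families and flops, and we introduce the invariant that will distinguish our threefolds.

We work over a field $k$ with algebraic closure $\bar k$.
Varieties are geometrically integral, and functors are exact and $k$-linear.
For a smooth projective variety $X$ we write $N(X)$ for $\Pic(X_{\bar k})$ modulo numerical equivalence, and $\rho(X)$ for its rank.

\subsection{Bounded families}

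\begin{dfn}
A set of smooth projective varieties over $k$ is \emph{bounded} if there is a smooth projective morphism $\mathcal{X}\to B$, with $B$ of finite type over $\bar k$, such that every variety in the set is isomorphic over $\bar k$ to the fibre over a closed point of $B$.
\end{dfn}

\begin{dfn}
A \emph{cubic lattice} is a free abelian group $\Lambda$ of finite rank with a symmetric trilinear form $\Lambda^3\to\ZZ$, written $(u,v,w)\mapsto uvw$.
\end{dfn}

For a smooth projective threefold $X$, the intersection product makes $N(X)$ a cubic lattice.

\begin{lem}\label{lem:bounded}
In a bounded set of smooth projective threefolds with $H^2(X,\OO_X)=0$, the cubic lattices $N(X)$ fall into finitely many isomorphism classes.
\end{lem}

\begin{proof}
By semicontinuity we may assume that $H^2(\OO)$ vanishes on all fibres of $\mathcal{X}\to B$.
Treating one component at a time, we may also assume that $B$ is integral, with generic point $\eta$.
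Given a closed point $b$, choose a complete discrete valuation ring with algebraically closed residue field whose spectrum maps to $B$, with the generic point going to $\eta$ and the closed point to $b$.

We obtain a specialisation homomorphism from the Picard group of the geometric generic fibre to that of the special fibre, and it preserves intersection numbers.
It is surjective, because the vanishing of $H^2(\OO)$ and Grothendieck's existence theorem allow us to lift line bundles.
Moreover, if $H$ is ample, a divisor $D$ on a threefold is numerically trivial if and only if $DH^2=D^2H=0$, see \cite{Kle71}.
Hence, specialisation induces an isomorphism of cubic lattices $N(\mathcal{X}_{\bar\eta})\simeq N(\mathcal{X}_b)$.
\end{proof}

\begin{rmk}\label{rmk:homotopy}
Assume that $k=\CC$ and that $H^2(X,\QQ)$ is spanned by divisor classes.
Then $N(X)$ is $H^2(X,\ZZ)$ modulo torsion, with the cup product.
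Reversing the orientation changes the sign of the form, which gives an isomorphic cubic lattice via $v\mapsto -v$.
Therefore, two homotopy equivalent threefolds of this kind have isomorphic cubic lattices.
\end{rmk}

\begin{lem}\label{lem:product}
Let $X_i$, $i\in I$, be smooth projective threefolds with $H^1(X_i,\OO)=0$, and let $Y$ be a smooth projective variety.
If $\{X_i\times Y\}$ is bounded, then so is $\{X_i\}$.
\end{lem}

\begin{proof}
We may assume $k=\bar k$.
Set $n=3+\dim Y$, and choose very ample line bundles $A_i$ on $X_i\times Y$ whose degrees $A_i^n$ are bounded.
As $H^1(X_i,\OO)=0$, we have $A_i=A_i'\boxtimes A_i''$, and both factors are very ample.
Then
\[
A_i^n=\binom{n}{3}(A_i')^3(A_i'')^{n-3}\geq (A'_i)^3 .
\]
Projectively embedded varieties of bounded dimension and degree form a bounded family \cite{Kle71}, and the claim follows.
\end{proof}

\subsection{Atiyah flops}

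Let $X$ be a smooth projective threefold and $R\subset X$ a curve isomorphic to $\PP^1_k$ with normal bundle $\OO(-1)^{\oplus 2}$.
We denote by $\pi\colon\widetilde X\to X$ the blow-up of $R$, and by $Q\simeq\PP^1\times\PP^1$ its exceptional divisor, with $\pi|_Q$ the first projection.
We have $\OO_Q(Q)\simeq\omega_{\widetilde X}|_Q\simeq\OO_Q(-1,-1)$.

\begin{dfn}
A \emph{projective flop} of $R$ is a smooth projective threefold $X^+$ together with a morphism $\pi_+\colon\widetilde X\to X^+$ which is the blow-up of a smooth curve, has exceptional divisor $Q$, and restricts on $Q$ to the second projection.
\end{dfn}

\begin{lem}\label{lem:existence}
Assume that there is a morphism from $X$ to a projective variety whose only fibre of positive dimension is $R$.
Then $R$ has a projective flop.
\end{lem}

\begin{proof}
The Stein factorisation gives a birational morphism $c\colon X\to\overline X$ onto a normal projective threefold, which contracts $R$ to a point and is an isomorphism elsewhere.
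By the theorem on formal functions this point is an ordinary double point, with complete local ring $k[[x,y,z,w]]/(xy-zw)$.
The non-trivial divisor classes of this ring are represented by the ideals $(x,z)^a$ and $(x,w)^a$, $a>0$.
These two classes are opposite to each other, and their blow-ups are the two small resolutions.

Let $A$ be a sufficiently ample divisor on $X$.
Then $X$ is the blow-up of $\overline X$ along the divisorial sheaf $c_*\OO(A)$.
Hence, the blow-up $X^+$ along $c_*\OO(-A)$ is the other small resolution, and it is projective by construction.
Both are dominated by the blow-up of the double point, which is $\widetilde X$.
\end{proof}

The first part of the next proposition is due to Bondal and Orlov \cite{BO95}, and the second is well known, see e.g. \cite{Fri91}.
We include the standard proofs to make clear that they hold over any field.

\begin{prop}\label{prop:flop}
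Let $X^+$ be a projective flop of $R\subset X$.
\begin{enumerate}
\item We have $\Db(X)\simeq\Db(X^+)$.
\item There is an isomorphism of groups $N(X)\to N(X^+)$, $z\mapsto z^+$, such that $(z^+)^3=z^3-(z\cdot R)^3$.
\end{enumerate}
\end{prop}

\begin{proof}
The blow-up formula of \cite{Orl92} gives semiorthogonal decompositions
\begin{align*}
\Db(\widetilde X)&=\langle\OO_Q(-2,-1),\,\OO_Q(-1,-1),\,\pi^*\Db(X)\rangle\\
&=\langle\OO_Q(-1,-1),\,\OO_Q(-1,0),\,\pi_+^*\Db(X^+)\rangle .
\end{align*}
In the first one, mutate $\OO_Q(-2,-1)$ to the far right.
Up to a shift it gets tensored with $\omega_{\widetilde X}^{-1}$, and so it becomes $\OO_Q(-1,0)$.
Then mutate $\pi^*\Db(X)$ to the right through this object.
The resulting decomposition begins with the same two objects as the second one.
Therefore, the last components agree, which proves (1).

For (2), notice that both $N(X)$ and $N(X^+)$ are identified with $N(\widetilde X)/\ZZ Q$.
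Set $r=z\cdot R$.
Intersecting with a curve contracted by $\pi_+$, we find $\pi_+^*z^+=\pi^*z+rQ$.
Since $(\pi^*z)^2Q=0$, $(\pi^*z)Q^2=-r$ and $Q^3=2$, we get $(z^+)^3=z^3-3r^3+2r^3$.
\end{proof}

\subsection{An invariant of cubic lattices}\label{subsect:invariant}

Let $\Lambda$ be a cubic lattice and $t\colon\Lambda\to\ZZ$ a surjective homomorphism.
We set
\[
W_t=\{v\in\ker t : vyz=0\ \text{ for all } y,z\in\ker t\}.
\]
Choose $\xi\in\Lambda$ with $t(\xi)=1$.
The formula $b_t(v,v')=vv'\xi$ defines a symmetric bilinear form on $W_t$, which does not depend on the choice of $\xi$.

\begin{dfn}
We call $t$ \emph{special} if $W_t$ has rank at least three and $\det b_t\neq0$.
In this case, we write $d(t)=|\det b_t|$.
\end{dfn}

\begin{lem}\label{lem:special}
If $t_1,\dots,t_r$ are special and pairwise non-proportional, then the sum $W_{t_1}+\dots+W_{t_r}$ is direct.
In particular, a cubic lattice has only finitely many special homomorphisms.
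\end{lem}

\begin{proof}
Let $t$ be special.
For $v\in W_t$ consider the rational linear form $\ell_v(z)=v\xi z-\frac12 t(z)\,v\xi\xi$.
Decomposing $y$ and $z$ according to $\Lambda=\ker t\oplus\ZZ\xi$, we see that
\[
vyz=t(y)\ell_v(z)+\ell_v(y)t(z)\qquad\forall\,y,z\in\Lambda .
\]
Notice that the restriction of $\ell_v$ to $W_t$ is $b_t(v,-)$.

Let $t'$ be special and not proportional to $t$, and define $\ell'_{v'}$ for $v'\in W_{t'}$ in the same way.
Computing the linear form $z\mapsto vv'z$ in two ways, we get
\begin{equation}\label{eq:twoways}
t(v')\,\ell_v+\ell_v(v')\,t=t'(v)\,\ell'_{v'}+\ell'_{v'}(v)\,t' .
\end{equation}
Fix $v'$ and restrict this equality to $W_t$.
As $v$ varies, the forms $t(v')\,b_t(v,-)$ stay in the span of the restrictions of $\ell'_{v'}$ and $t'$.
Since $b_t$ has rank at least three, we must have $t(v')=0$.
By symmetry, $t'(v)=0$.
Then \eqref{eq:twoways} says that $z\mapsto vv'z$ is a multiple of both $t$ and $t'$, and so it is zero.

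Now suppose that $v_1+\dots+v_r=0$ with $v_i\in W_{t_i}$, and choose $\xi_i$ with $t_i(\xi_i)=1$.
Multiplying by $w\in W_{t_i}$ and by $\xi_i$, we obtain $b_{t_i}(v_i,w)=0$ for every such $w$.
Hence $v_i=0$.
\end{proof}

\section{Flops of blown-up fibre products}\label{sect:main}

In this section we fix the following data over $k$:
\begin{itemize}
\item two smooth projective surfaces with morphisms $f\colon S\to\PP^1$ and $g\colon T\to\PP^1$, such that over each point of $\PP^1$ at least one of $f$ and $g$ is smooth;
\item a section $\sigma\subset S$ of $f$, and a section $e\subset T$ of $g$ with $e^2=-1$;
\item a smooth curve $\gamma\subset T$ which is disjoint from $e$ and dominates $\PP^1$.
\end{itemize}
We write $F$ for the class of a fibre on either surface, and we set
\[
Z=S\times_{\PP^1}T,\qquad\Gamma=\sigma\times_{\PP^1}\gamma\simeq\gamma,\qquad X=\Bl_\Gamma Z .
\]
At each point of $Z$ one of the two projections is smooth.
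Moreover, $f$ and $g$ have geometrically connected fibres because they have sections.
Thus, $Z$ and $X$ are smooth projective threefolds.
We make the assumption
\begin{equation}\label{eq:assumption}
N(Z)_\QQ\text{ is spanned by classes pulled back from $S$ and $T$.}
\end{equation}

\begin{thm}\label{thm:main}
Let $C\subset S$ be a section of $f$ with $C^2=-1$, and define a sublattice of $N(S)$ by
\[
M_C=\begin{cases}\langle\sigma,C\rangle^\perp&\text{if }\rho(T)=2,\\ \langle\sigma,C,F\rangle^\perp&\text{if }\rho(T)>2.\end{cases}
\]
Then $X$ has a projective flop $X_C$, with $\Db(X_C)\simeq\Db(X)$, for which there is a surjective homomorphism $t\colon N(X_C)\to\ZZ$ such that $(W_t,b_t)$ is isometric to $M_C$ with the intersection form of $S$.
\end{thm}

The proof has three steps: the construction of $X_C$ (Proposition \ref{prop:partner}), the computation of its cubic form (Proposition \ref{prop:cubic}), and the computation of $W_t$ (Proposition \ref{prop:vertex}).

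\subsection{The partners}

The surface $S_e=S\times_{\PP^1}e\subset Z$ is isomorphic to $S$.
It does not meet $\Gamma$, and so we may regard it as a surface in $X$.
It contains the curve $R_C=C\times_{\PP^1}e\simeq\PP^1$.

\begin{prop}\label{prop:partner}
The curve $R_C\subset X$ has normal bundle $\OO(-1)^{\oplus2}$ and admits a projective flop $X_C$.
In particular, $\Db(X_C)\simeq\Db(X)$.
\end{prop}

\begin{proof}
The morphisms $f$ and $g$ are smooth along their sections.
Hence, the normal bundle of $R_C$ is the direct sum of the normal bundles of $C\subset S$ and $e\subset T$, and both have degree $-1$.

Let $S\to\overline S$ and $T\to\overline T$ be the contractions of the $(-1)$-curves $C$ and $e$, and consider the morphism $Z\to\overline S\times\overline T$.
Each of its geometric fibres has the form $S'\times_{\PP^1}T'$, where $S'$ is a point or $C$, and $T'$ is a point or $e$.
As $C$ and $e$ are sections, such a fibre has at most one point unless it is $R_C$.
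By Lemma \ref{lem:existence}, the curve $R_C\subset Z$ has a projective flop $Z_C$.

The map $Z\dashrightarrow Z_C$ is an isomorphism near $\Gamma$.
Therefore, $X_C=\Bl_\Gamma Z_C$ is a projective flop of $R_C\subset X$, and the last claim follows from Proposition \ref{prop:flop}.
\end{proof}

\subsection{The cubic form}

We use the same letters for classes on $S$ and $T$ and for their pullbacks.
We denote by $E$ the exceptional divisor of $X\to Z$, and by $\delta$ the degree of the normal bundle of $\Gamma$.
We also set $h=\gamma\cdot F>0$.
From now on, we identify the groups $N(X)$ and $N(X_C)$ as in Proposition \ref{prop:flop}.

\begin{prop}\label{prop:cubic}
The group $N(S)$ is a direct summand of $N(X)$, and
\[
N(X)_\QQ=\frac{N(S)_\QQ\oplus N(T)_\QQ}{\QQ\,(F,-F)}\oplus\QQ E .
\]
For $x\in N(S)_\QQ$, $y\in N(T)_\QQ$ and $a\in\QQ$, the cube of $x+y+aE$ on $X_C$ is
\begin{equation}\label{eq:cubic}
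3(y\cdot F)\,x^2+3(x\cdot F)\,y^2-3a^2(h\,x\cdot\sigma+y\cdot\gamma)-\delta a^3-(x\cdot C+y\cdot e)^3,
\end{equation}
where the products are computed on $S$ and $T$.
\end{prop}

\begin{proof}
Restriction to $S_e$ is a left inverse of the pullback $N(S)\to N(X)$, which proves the first claim.

The restrictions of $x+y\in N(Z)_\QQ$ to $S_e\simeq S$ and to $\sigma\times_{\PP^1}T\simeq T$ are $x+(y\cdot e)F$ and $(x\cdot\sigma)F+y$, respectively.
If both vanish, then $(x,y)$ is a multiple of $(F,-F)$.
Conversely, the two fibre classes have the same pullback.
Together with \eqref{eq:assumption}, this gives the description of $N(X)_\QQ$.

A general fibre of $Z\to S$ maps isomorphically onto a fibre of $g$, and so the intersection number of $x,x,y$ on $Z$ is $(y\cdot F)\,x^2$.
The same holds with the roles of $S$ and $T$ exchanged, and the cube of a class pulled back from a surface is zero.
This gives the first two terms of \eqref{eq:cubic}.
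The next two come from the formula $(z+aE)^3=z^3-3a^2(z\cdot\Gamma)-\delta a^3$ for the blow-up of a curve, because $\Gamma\to\sigma$ has degree $h$ and $\Gamma\to\gamma$ is an isomorphism.
The last term is given by Proposition \ref{prop:flop}.
\end{proof}

\subsection{The lattice}

Let $t\colon N(X_C)=N(X)\to\ZZ$ be the intersection number with a general fibre of $X\to S$.
Thus, $t(x+y+aE)=y\cdot F$.
As $t(e)=1$, this homomorphism is surjective.

\begin{prop}\label{prop:vertex}
In the cubic lattice $N(X_C)$ we have $W_t=M_C$, and $b_t$ is the intersection form of $S$.
\end{prop}

\begin{proof}
Set $U=\langle F,e\rangle^\perp\subset N(T)_\QQ$.
The intersection form is non-degenerate on $\langle F,e\rangle$, hence on $U$.
Moreover, $U=0$ if and only if $\rho(T)=2$.
Since $F^\perp=\QQ F\oplus U$, we have
\[
(\ker t)_\QQ=N(S)_\QQ\oplus U\oplus\QQ E .
\]
On this space \eqref{eq:cubic} becomes
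\[
\varphi(x,u,a)=3(x\cdot F)\,u^2-3a^2(h\,x\cdot\sigma+u\cdot\gamma)-\delta a^3-(x\cdot C)^3 .
\]
A vector $(x_0,u_0,a_0)$ lies in $(W_t)_\QQ$ exactly when the derivative of $\varphi$ in its direction vanishes identically.
One third of this derivative is
\begin{multline*}
(x_0\cdot F)\,u^2+2(x\cdot F)(u_0\cdot u)-2a_0a\,(h\,x\cdot\sigma+u\cdot\gamma)\\
-a^2(h\,x_0\cdot\sigma+u_0\cdot\gamma+\delta a_0)-(x_0\cdot C)(x\cdot C)^2 .
\end{multline*}
We separate the terms according to their degrees in $x$, $u$ and $a$.
The part which is bilinear in $(x,a)$ vanishes if and only if $a_0=0$.
The part which is bilinear in $(x,u)$ vanishes if and only if $u_0=0$.
Once $a_0$ and $u_0$ are zero, the remaining parts vanish if and only if $x_0\cdot\sigma=x_0\cdot C=0$ and, when $U\neq0$, also $x_0\cdot F=0$.
Therefore, $(W_t)_\QQ=(M_C)_\QQ$.
As $N(S)$ is a direct summand of $N(X_C)$, we get $W_t=M_C$.

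Finally, take $x\in M_C$ and substitute $y=\lambda e$, $a=0$ in \eqref{eq:cubic}.
The coefficient of $\lambda$ is $3b_t(x,x)$ by definition, and it equals $3x^2$ because $x\cdot C=0$.
\end{proof}

This concludes the proof of Theorem \ref{thm:main}.

\section{Examples}

We now choose the surfaces $S$ and $T$.
We will use the standard fact that, in a unimodular lattice, a non-degenerate primitive sublattice and its orthogonal complement have the same determinant up to sign.

\subsection{Rational threefolds}

Let $[s_0:s_1]$ be coordinates on $\PP^1$.
Consider the Weierstrass fibration $S_0\to\PP^1$, with fundamental line bundle $\OO(1)$, given by
\[
y^2+s_0^3\,y=x^3+s_1^4\,x .
\]
It is defined over the prime field of $k$.
Its discriminant $-27s_0^{12}-64s_1^{12}$ is non-zero in every characteristic, and all its fibres are geometrically integral.
Thus, $S_0$ is a normal Gorenstein surface, with $\omega_{S_0}\simeq\OO(-F)$.
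We choose over the prime field a projective resolution of $S_0$ which is an isomorphism over the smooth locus, and we call $S$ its base change to $k$.

Let $\sigma$ be the zero section and $P$ the section $x=y=0$.
These two sections are disjoint.
Along $P$ the partial derivatives of the equation with respect to $x$ and $y$ are $-s_1^4$ and $s_0^3$, which have no common zero.
Hence, $P$ lies in the smooth locus of $S_0\to\PP^1$.
This locus is a group scheme over $\PP^1$, and so it contains the multiples $C_m$ of $P$ for the group law, $m\geq1$.
We regard $\sigma$ and the $C_m$ as sections of $f\colon S\to\PP^1$.
By adjunction, they have self-intersection $-1$.

\begin{lem}\label{lem:surface}
The surface $S$ is geometrically rational and $\rho(S)\geq10$.
For every $m\geq1$ the lattice $\langle\sigma,C_m\rangle^\perp\subset N(S)$ has rank $\rho(S)-2$ and determinant $\pm(m^2-2)$.
\end{lem}

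\begin{proof}
The divisor $C_m-\sigma-m(P-\sigma)$ is linearly trivial on the generic fibre.
As the fibres of $S_0$ are integral, it is linearly equivalent on $S_0$, and therefore on $S$, to $cF$ for some $c\in\ZZ$.
Since $(P-\sigma)^2=-2$ and $(P-\sigma)\cdot F=0$, we get $(C_m-\sigma)^2=-2m^2$, that is, $C_m\cdot\sigma=m^2-1$.
Intersecting with $\sigma$, we find $c=m^2-m$.
Hence
\[
C_m=\sigma+m\beta,\qquad\text{where }\ \beta=P-\sigma+(m-1)F,
\]
and we have $\beta^2=-2$, $\beta\cdot\sigma=m$ and $\beta\cdot F=0$.
In particular, the $(-1)$-curves $C_m$ have pairwise distinct classes.

All plurigenera of $S$ vanish because $\omega_{S_0}\simeq\OO(-F)$, and so $S_{\bar k}$ is birationally ruled.
On an irrational ruled surface the $(-1)$-curves are components of the finitely many singular fibres of the ruling.
Therefore, $S_{\bar k}$ is rational and $N(S)$ is unimodular.
If we had $\rho(S)\leq9$, then $K_S^2>0$ and $K_S^\perp$ would be negative definite.
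This would leave only finitely many classes $D$ with $D^2=K_S\cdot D=-1$.
Thus, $\rho(S)\geq10$.

The sublattice $\ZZ\sigma+\ZZ\beta$ has determinant $2-m^2\neq0$, and it has the same orthogonal complement as $\langle\sigma,C_m\rangle$.
It remains to check that it is primitive.
Suppose that $p\sigma+q\beta\in N(S)$ with $p,q\in\QQ$.
Intersecting with $F$ gives $p\in\ZZ$.
Then $q\beta\in N(S)$, so that $2q^2\in\ZZ$, which forces $q\in\ZZ$.
\end{proof}

\begin{thm}\label{thm:rational}
Let $k$ be any field.
There exist geometrically rational smooth projective threefolds $X_1,X_2,\dots$ over $k$ which have equivalent derived categories and pairwise non-isomorphic cubic lattices.
They are pairwise non-isomorphic over $\bar k$, and no infinite subset of them is bounded.
If $k=\CC$, no two of them are homotopy equivalent.
\end{thm}

\begin{proof}
Let $T$ be the blow-up of $\PP^2$ at a rational point, $g$ the projection from that point, and $e$ the exceptional curve.
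Let $\gamma$ be the preimage of a line missing the point.
The morphism $g$ is smooth and $Z\to S$ is a $\PP^1$-bundle, and so \eqref{eq:assumption} holds.
Set $X_m=X_{C_m}$.
These threefolds are geometrically rational, and by Theorem \ref{thm:main} their derived categories are all equivalent to $\Db(X)$.

By Theorem \ref{thm:main} and Lemma \ref{lem:surface}, the cubic lattice $N(X_m)$ has a special homomorphism $t$ such that $W_t$ has rank $\rho(S)-2\geq8$ and
\[
d(t)=|m^2-2| .
\]
The rank of $N(X_m)$ is $\rho(S)+2$.
Therefore, by Lemma \ref{lem:special}, for every special $t'\neq\pm t$ the group $W_{t'}$ has rank at most four.
It follows that $\pm t$, and with it the number $|m^2-2|$, is determined by the cubic lattice.
These numbers are pairwise distinct for $m\geq1$.

The cohomology of the structure sheaf is unchanged by smooth blow-ups and by passing to $\PP^1$-bundles.
Thus, $H^i(X_m,\OO)\simeq H^i(S,\OO)=0$ for $i>0$.
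The remaining claims now follow from Lemma \ref{lem:bounded} and Remark \ref{rmk:homotopy}.
\end{proof}

\subsection{Non-negative Kodaira dimension}

In this subsection $k=\CC$.

\begin{thm}\label{thm:kodaira}
For each $\kappa\in\{0,1,2\}$ there exists a smooth projective threefold of Kodaira dimension $\kappa$ with infinitely many Fourier--Mukai partners, no two of which are homotopy equivalent.
These partners have $b_1=0$.
\end{thm}

Let $f\colon S\to\PP^1$ be the blow-up of the base locus of a Lefschetz pencil of plane cubics, and let $\sigma$ be one of the exceptional curves.
All fibres of $f$ are integral and $K_S=-F$.
In particular, every section of $f$ is a $(-1)$-curve.

Set $B=\PP^1\times\PP^1$, and let $H$ be $\OO(2,2)$, $\OO(2,3)$ or $\OO(3,3)$ according as $\kappa$ is $0$, $1$ or $2$.
Let $g\colon T\to\PP^1$ be the blow-up of the base locus of a Lefschetz pencil in $|H|$.
We take for $e$ one of the exceptional curves, and for $\gamma$ the preimage of a smooth member of $|H|$ missing the base locus.
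Composing $g$ with an automorphism of $\PP^1$, we can assume that $f$ and $g$ have no common critical value.
Hence, we have the data required in Section \ref{sect:main}.

\begin{lem}\label{lem:leray}
We have $b_1(Z)=0$, and $H^2(Z,\QQ)$ is spanned by divisor classes pulled back from $S$ and $T$.
In particular, \eqref{eq:assumption} holds.
\end{lem}

\begin{proof}
Write $R^if=R^if_*\QQ$ and $R^ig=R^ig_*\QQ$.
Let $V_f$ and $V_g$ be the first rational cohomology groups of smooth fibres of $f$ and $g$.
Since $b_1(\PP^2)=b_1(B)=0$, they have no monodromy invariants.
By Poincar\'e duality, they have no coinvariants either.
The singular fibres are nodal, and so $R^1f$ and $R^1g$ have no sections supported at a point.
It follows that $H^0$ and $H^2$ of both sheaves vanish.
The Leray spectral sequence then gives
\[
b_2(S)=1+h^1(R^1f)+h^0(R^2f),\qquad b_2(T)=1+h^1(R^1g)+h^0(R^2g).
\]

We claim that $H^0(R^1f\otimes R^1g)=0$.
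Near every point of $\PP^1$ one of the two factors is locally constant.
Hence, the tensor product has no sections supported at a point, and a global section is determined by a monodromy invariant element of $V_f\otimes V_g$.
Choose a topological disc containing all critical values of $f$ and none of those of $g$.
The loops in this disc act trivially on $V_g$ and generate the monodromy group of $V_f$, which proves the claim.

By the K\"unneth formula and the Leray spectral sequence of $Z\to\PP^1$, we obtain $b_1(Z)=0$ and
\[
b_2(Z)\leq1+h^1(R^1f)+h^1(R^1g)+h^0(R^2f)+h^0(R^2g)=b_2(S)+b_2(T)-1 .
\]
The surfaces $S$ and $T$ are rational, and so their second cohomology is spanned by divisors.
The restriction argument in the proof of Proposition \ref{prop:cubic}, which does not use \eqref{eq:assumption}, shows that the pullbacks of these divisors span a subspace of dimension $b_2(S)+b_2(T)-1$.
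\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kodaira}]
The threefold $Z$ is a divisor in $S\times T$, whose class is the sum of the two fibre classes.
By adjunction and the equality $K_S=-F$, the class $K_Z$ is the pullback of $K_T+F$.
The latter is in turn the pullback of $K_B+H$.
As $Z\to B$ has connected fibres, the Kodaira dimension of $Z$, and hence of $X$, is the Iitaka dimension of $K_B+H$, which is $\kappa$.

The lattice $\Theta=\langle\sigma,F\rangle^\perp\subset N(S)$ is unimodular and negative definite of rank eight.
Take a primitive vector $\alpha\in\Theta$.
The class $\sigma+\alpha$ has degree one on the generic fibre of $f$, and so it is linearly equivalent there to a section $C$.
As the fibres are integral, we have $C=\sigma+\alpha+cF$ for some $c\in\ZZ$.
Since $\rho(T)>2$, the lattice $M_C$ is the orthogonal complement of $\alpha$ in $\Theta$.
It has rank seven and determinant $\pm\alpha^2$.

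By Theorem \ref{thm:main}, the cubic lattice of the partner $X_C$ has a special homomorphism $t$ with $d(t)=|\alpha^2|$.
These numbers are unbounded as $\alpha$ varies.
By Lemma \ref{lem:special}, a single cubic lattice accounts for only finitely many of them.
Therefore, the lattices $N(X_C)$ fall into infinitely many isomorphism classes.

Finally, $X_C$ is related to $Z$ by blow-ups and blow-downs of smooth curves.
Hence, Lemma \ref{lem:leray} implies that $b_1(X_C)=0$ and that $H^2(X_C,\QQ)$ is spanned by divisors.
We conclude by Remark \ref{rmk:homotopy}.
\end{proof}

\subsection{Higher dimensions}

\begin{cor}\label{cor:higher}
Let $n\geq3$ and $\kappa\in\{-\infty,0,\dots,n-1\}$.
There exists a smooth complex projective variety of dimension $n$ and Kodaira dimension $\kappa$ whose Fourier--Mukai partners are not bounded.
\end{cor}

\begin{proof}
Let $X$ be one of the threefolds used in Theorems \ref{thm:rational} and \ref{thm:kodaira}, and let $Y$ be a product of $n-3$ curves, each of genus one or two.
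The Kodaira dimension is additive under products, and so we can choose $X$ and $Y$ in such a way that $X\times Y$ has Kodaira dimension $\kappa$.

The equivalences $\Db(X_C)\simeq\Db(X)$ are of Fourier--Mukai type, and therefore they induce equivalences $\Db(X_C\times Y)\simeq\Db(X\times Y)$.
The threefolds $X_C$ have $H^1(\OO)=H^2(\OO)=0$, and they are not bounded by Lemma \ref{lem:bounded}.
By Lemma \ref{lem:product}, neither are the products $X_C\times Y$.
\end{proof}

\section{Gluing and semiorthogonal components}

A complex surface has finitely many Fourier--Mukai partners.
In this section we show that, nevertheless, the surfaces whose derived categories embed in a given one need not be bounded.

Let $\mathcal{A}$ and $\mathcal{B}$ be pretriangulated dg-categories.
Let $\psi(A,B)$ be a bimodule, contravariant in $A\in\mathcal{A}$ and covariant in $B\in\mathcal{B}$.
The \emph{gluing} along $\psi$ is the pretriangulated dg-category generated by full copies of $\mathcal{A}$ and $\mathcal{B}$, in which the complex of morphisms from $A$ to $B$ is $\psi(A,B)$ and the one from $B$ to $A$ is zero.
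We use the standard dg-enhancements of derived categories, and the following two results.
\begin{enumerate}
\item[(a)] A pretriangulated dg-category with a semiorthogonal decomposition $\langle\mathcal{A},\mathcal{B}\rangle$ is quasi-equivalent to the gluing of $\mathcal{A}$ and $\mathcal{B}$ along the bimodule of morphisms between them \cite[Section 4]{KL15}.
\item[(b)] Let $Y_1$ and $Y_2$ be smooth projective varieties.
The gluing of $\Db(Y_1)$ and $\Db(Y_2)$ along a bimodule whose values have finite-dimensional total cohomology embeds fully faithfully in $\Db(V)$ for some smooth projective scheme $V$ \cite[Section 4]{Orl16}.
\end{enumerate}

\begin{thm}\label{thm:gluing}
Let $Y$ be a smooth projective variety and $L$ a line bundle on $Y$, and set $P_m=\PP(\OO_Y\oplus L^m)$.
There exists a smooth projective scheme $V$ such that $\Db(P_m)$ is equivalent to an admissible subcategory of $\Db(V)$ for every $m\in\ZZ$.
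\end{thm}

\begin{proof}
Write $p_m\colon P_m\to Y$ for the projection, with the convention $p_{m*}\OO(1)=\OO_Y\oplus L^m$.
By \cite{Orl92} we have $\Db(P_m)=\langle p_m^*\Db(Y),\,p_m^*\Db(Y)\otimes\OO(1)\rangle$.
Hence, by (a) and the projection formula, $\Db(P_m)$ is the gluing of two copies of $\Db(Y)$ along
\[
\psi_m(A,B)=\RHom_Y(A,\,B\otimes(\OO_Y\oplus L^m)).
\]

Let $j_0,j_1\colon Y\to P_1$ be the sections with $j_0^*\OO(1)\simeq\OO_Y$ and $j_1^*\OO(1)\simeq L$.
Let $\mathcal{G}$ be the gluing of $\Db(P_1)$ and $\Db(Y)$ along
\[
\psi(A,B)=\RHom_Y(j_0^*A\oplus j_1^*A,\,B).
\]
By (b), the category $\mathcal{G}$ embeds fully faithfully in some $\Db(V)$, and $V$ does not depend on $m$.

For every $m$ the functor $A\mapsto p_1^*A\otimes\OO(-m)$ embeds $\Db(Y)$ fully faithfully in $\Db(P_1)$.
We have quasi-isomorphisms of bimodules
\[
\psi(p_1^*A\otimes\OO(-m),\,B)\simeq\RHom_Y(A\oplus(A\otimes L^{-m}),\,B)\simeq\psi_m(A,B).
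\]
Therefore, the subcategory of $\mathcal{G}$ generated by $p_1^*\Db(Y)\otimes\OO(-m)$ and by the second component $\Db(Y)$ is equivalent to $\Db(P_m)$.
Its image in $\Db(V)$ is admissible because $P_m$ is smooth and projective.
\end{proof}

\begin{rmk}
When $Y$ is a point, $\mathcal{G}$ is the derived category of Bondal's quiver, which Kuznetsov used in \cite{Kuz13} to give a counterexample to the Jordan--H\"older property.
\end{rmk}

\begin{ex}
For $Y=\PP^1$ and $L=\OO(1)$, the category $\Db(V)$ contains the derived category of every Hirzebruch surface.
For $Y=\PP^2$ and $L=\OO(1)$ we have $(-K_{P_m})^3=54+2m^2$.
Thus, even the Chern numbers of the threefolds whose derived categories embed in a fixed $\Db(V)$ can be unbounded.
\end{ex}

\end{document}
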